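# Suppression of the tunneling density of states at a backward scatterer of any strength in Tomonaga–Luttinger liquids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponent of the tunneling density of states (DOS) near a backward scattering defect in a Tomonaga–Luttinger liquid, for every repulsive interaction parameter $g$ and every nonzero strength of the defect. No flow to strong coupling is assumed. Upper and lower bounds that agree up to constants give the exponent $1/g-1$ and exclude the enhancement predicted by mean field theory. The proof extends to electrons with spin and to quantum Hall edges.

PACS: 71.10.Pm, 73.40.Gk, 72.10.Fk

A tunneling contact on a quantum wire measures the local DOS. In a clean spinless Tomonaga–Luttinger (TL) liquid the DOS vanishes at the Fermi energy as $\epsilon^{(g-1)^2/(2g)}$. Oreg and Finkel'stein (OF) [1] asked how this changes at a defect that scatters electrons backward. A mean field treatment of the associated Coulomb gas led them to $\epsilon^{1/(2g)-1}$, which diverges for $1/2<g<1$. In this work we treat the same model without approximation, for all $0<g<1$ and any nonzero scattering amplitude. We prove that the DOS integrated up to the energy $\epsilon$ is at most a constant times $\epsilon^{1/g}$, at the defect and at any fixed distance from it. After averaging over any interval of positions, however short, it is also at least a constant times $\epsilon^{1/g}$.

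The exponent $1/g-1$ has long been expected. Kane and Fisher [2] obtained it by replacing the defect with an open end. Fabrizio and Gogolin [3] argued that OF had missed an orthogonality factor, which OF disputed [4]. At $g=1/2$ the question was settled by refermionization [5,6]. For other $g$ the derivations assume that the field is pinned and replace the cosine by a parabola [5,7], or truncate a renormalization group flow at weak interaction [8]. Another bosonization scheme has given exponents that depend on the barrier [9]. Pinning itself was predicted by Schmid and Bulgadaev [10] and is supported by the Bethe ansatz conductance [11]. What is new here is a proof of the DOS exponent over the whole repulsive range, with no logarithmic corrections.

We use correlation inequalities to cut the problem into independent pieces. A Ward identity and a fusion rule then show that the field is pinned, and a recursion in scale gives a power law for the error. Finally we control the pinning while the tunneling electron reverses the sign of the potential. Spin and quantum Hall edges are discussed at the end.

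We begin with spinless electrons and set the plasmon velocity and the cutoff length to one. With $[\Phi(x),\Theta(x')]=i\pi\,\mathrm{sgn}(x-x')$, the model is

$$
H=\int dx\Big[\frac{(\partial_x\Phi)^2}{8\pi g}+\frac{g(\partial_x\Theta)^2}{2\pi}\Big]-z\,i\kappa_R\kappa_L\cos(\Phi(0)+\varphi_u),\tag{1}
$$

$$
\psi(x)=\frac{e^{-i\Theta(x)}}{\sqrt{2\pi}}\Big[\kappa_Re^{i(k_Fx-\Phi(x)/2)}+\kappa_Le^{-i(k_Fx-\Phi(x)/2)}\Big].\tag{2}
$$

Here $z=|U(2k_F)|/\pi>0$, and $\kappa_{R,L}$ are Majorana Klein factors. As in Ref. [1], momentum integrals carry the cutoff $e^{-|p|}$. The free propagator between $\Phi(t,x)$ and $\phi(t)\equiv\Phi(t,0)$ in imaginary time is therefore

$$
C_x(\omega)=4g\int_0^\infty\frac{e^{-p}\cos px}{p^2+\omega^2}\,dp,\qquad C\equiv C_0 .\tag{3}
$$

The zero-temperature DOS is defined by

$$
G(\tau,x)=\langle\psi(\tau,x)\psi^\dagger(0,x)\rangle=\int_0^\infty\varrho(\epsilon,x)e^{-\epsilon\tau}d\epsilon .
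$$

Holes are treated in the same way.

For a function $\theta(t)$, called the twist, weight the free field by $\exp[z\int\cos(\phi+\theta)dt]$, with the constant mode uniform on a circle. Denote the partition function by $Z_\theta$, the average by $\langle\cdot\rangle_\theta$, and put $f(\theta)=Z_\theta/Z_0$. An average without a subscript has $\theta=0$.

The operator $i\kappa_R\kappa_L=\pm1$ commutes with $H$ and is reversed by $\psi$, so the cosine changes sign for $0<t<\tau$. The factors $e^{\mp i\Theta}$ contribute their free correlator and shift $\phi(t)$ by their contraction with it. After a shift and a reflection of $\Phi$, and with $Y_t=\Phi(t,x)$,

$$
G(\tau,x)=\frac{f(\theta_x)}{\pi(1+\tau)^{1/(2g)}}\Big\langle\cos\frac{Y_\tau-Y_0}{2}+\cos\Big(\frac{Y_\tau+Y_0}{2}+2k_Fx+\gamma\Big)\Big\rangle_{\theta_x},\tag{4}
$$

$$
\theta_x(t)=\pi\mathbf 1_{(0,\tau)}(t)-\alpha(t)+\alpha(t-\tau),\qquad \alpha(t)=\mathrm{sgn}\,t\,\arctan\frac{x}{1+|t|}.
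$$

The constant $\gamma$ depends only on $\varphi_u$. This exact representation is that of Refs. [1,7]. Below, $\lesssim$ means inequality up to a constant independent of the large scales.

Write $\phi(\sigma)=\int\sigma\phi$, and call $\int\sigma$ the charge of $\sigma$. For any centered Gaussian field weighted by the exponential of a positive combination of terms $\cos(\phi(\sigma)+\theta_\sigma)$,

$$
\langle\cos\phi(\sigma);\cos\phi(\sigma')\rangle\ge0,\qquad
\langle\cos(\phi(\sigma)+y)\rangle_\theta\le\langle\cos\phi(\sigma)\rangle ,\tag{5}
$$

where the semicolon denotes a covariance. These are the inequalities of Ginibre [12] and of Messager, Miracle-Solé and Pfister [13]; see also Ref. [14]. To prove them, write two copies of the field as $a\pm b$, with $a,b$ independent and identically distributed. The sum and the difference of the cosines of the two copies each factor into a function of $a$ times the same function of $b$. Expanding the exponential then gives a sum of squares.

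A term $(\phi(\sigma)-y)^2$ in the action is a limit of cosines, and $e^{\phi(\sigma)}$ is a limit of such Gaussian factors. Say that a model is *weakened* when cosines are removed or its covariance is increased. Differentiating in the couplings and using (5), we find that weakening lowers $\langle\cos\phi(\sigma)\rangle$ and raises $\langle\phi(\sigma)^2\rangle$, $\langle e^{\phi(\sigma)}\rangle$ and $f(\theta)$. In particular $f\le1$, and exponential moments are bounded by their Gaussian values.

If the defect acts only for $|t|<T$, this monotonicity also gives a translation invariant limit $T\to\infty$. Twisted averages converge too, because a shift of $\phi$ removes $\theta_x$ outside a bounded interval.

Since $e^{-p}\le(1+p^2)^{-1}$, we have $C\le2\pi g/(|\omega|+\omega^2)$. The model can thus be weakened to

$$
S_D=\frac1{4\pi g}\Big[\int_D|\nabla\phi|^2+m\int_I\dot\phi^2dt\Big]-z\int_I\cos(\phi+\theta)\,dt ,\tag{6}
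$$

with $m=1$, $D$ the upper half-plane, and $I$ the real axis. We call the model (6) on a subdomain $D$, with free boundary conditions and $I\subset\partial D\cap\mathbb R$, a *cell*. Cutting a cell into smaller cells, lowering $z$ or $m$, and raising $g$ are all weakenings.

Let $\|Y\|$ mean $|Y|$ for a neutral functional $Y=\phi(\sigma)$, and the distance from $Y$ to $2\pi\mathbb Z$ for a nonzero integer charge. In these two cases put $b(Y)=e^{-Y^2/(2w^2)}$ and $b(Y)=e^{(\cos Y-1)/w^2}$, respectively. In each of several disjoint cells let $F_j$ be $1$, an exponential of a neutral functional, or $b(Y-y)$. Put $F_j^0=b(Y)$ in the last case and $F_j^0=1$ otherwise. Each $F_j$ is a twisted version of $F_j^0\le1$, so monotonicity gives

$$
f(\theta)\Big\langle\prod_jF_j\Big\rangle_\theta\le\prod_j\frac{f_j(\theta)\langle F_j\rangle_{\theta,j}}{\langle F_j^0\rangle_j}.\tag{7}
$$

We use (7) in two ways. First, consider a half-annulus with radii $s$ and $Rs$, and drop its boundary terms. Then

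$$
\langle e^{\lambda L}\rangle=R^{\pi^2g\lambda^2},\qquad L=\int_{s<|t|<Rs}\phi(t)\,\frac{dt}{t}.\tag{8}
$$

Second, $\int\|y\|^2b(Y-y)\,dy/w$ is comparable to $\|Y\|^2+w^2$. Choose $w^2=p\equiv\langle\|Y\|^2\rangle_j$, so that $\langle b(Y)\rangle_j\ge e^{-1/2}$ by Jensen's inequality. A factor $\|Y\|^2$ in an untwisted cell then contributes $O(p)$ to (7).

If the twist extends to the cell with bounded quadratic action, a shift of $\phi$ turns it into an exponential with bounded moments. By the Schwarz inequality, the factor $\|(\phi+\theta)(\sigma)\|^2$ then contributes $O(p^{1/2})$.

We now show that the defect survives at large scales. Let $X$ be the average of $\phi$ over the arc of a half-disc cell of radius $\ell$. We claim that for all $z,m>0$

$$
\liminf_{\ell\to\infty}\langle\cos X\rangle\ge A(g)>0.\tag{9}
$$

Fix a large $R$. On the middle half of the diameter place $N=\lfloor R/4\rfloor$ equally spaced half-discs that are $R$ times smaller. Repeat until the radius lies in $[1,R)$, and keep boundary terms only at that last level. Weaken the gluing so that a half-disc shares only its arc average with its surroundings. Adding Gaussian noise to such a link is a further weakening.

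The weight of a half-disc is now a function $W(X)=1+2\sum_{k\ge1}a_k\cos kX$ with $a_k\ge0$. It obeys the recursion

$$
W'(X)\propto\mathbb E\prod_{i=1}^NW(X+\xi_i),
$$

where the $\xi_i$ are the Gaussian differences between inner and outer arc averages. Their variances are $2g\ln R+O(1)$. The lower bound follows by filling the holes, and the upper bound by sending a unit flux radially through the region above them. Because $g<1$, we have $\Lambda=\sum_ie^{-\mathrm{Var}\,\xi_i/2}\ge4$ and $\mathrm{Var}\,\xi_i\ge1$ for large $R$.

Suppose that $q=W(0)-1$ satisfies $q\le4a_1$ and $q\le N^{-2}$. All Fourier terms in the product are nonnegative. Those linear in $W-1$ give a first coefficient $\Lambda a_1$, and higher harmonics of total weight at most $2e^{-3/2}\Lambda a_1$. The nonlinear terms sum to at most $N^2q^2\le\min(1,4a_1)$. Hence $a_1'\ge2a_1$ and $q'\le4a_1'$.

If $q'>N^{-2}$, add noise until $q'=N^{-2}$. This preserves $q'\le4a_1'$. Noise also enforces both conditions in the smallest half-discs, where $a_1>0$. Thus $a_1$ doubles until it reaches $A=1/(4N^2)$ and never falls below that value, which proves (9). Integrating out the interior field replaces $X$ by a unit-charge functional on the diameter, and only increases the average in (9).

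Next we show that the field becomes constant. Take the half-plane with $I=[-\ell,\ell]$, and expand $\phi(\ell\cos\beta)=\sum_{j\ge0}\phi_j\cos j\beta$. The bulk action is $S=\sum_jj\phi_j^2/(8g)$. We claim that

$$
\langle\phi_1^2\rangle\to0\qquad(\ell\to\infty).\tag{10}
$$

Since raising $g$ is a weakening, we may assume that $g=(2Q-1)^2/(4Q^2)$ with $Q$ a positive integer.

The flow $\sin k\beta\,\partial_\beta$ reparametrizes $I$ smoothly. With $\partial_j=\partial/\partial\phi_j$, it acts on functionals as

$$
\delta_k=-\tfrac12k\phi_k\partial_0+\tfrac12\sum_{j\ge1}\big[(j-k)\phi_{|j-k|}-(j+k)\phi_{j+k}\big]\partial_j .
$$

It changes $S$ by a quadratic form with a smooth kernel. In particular $\delta_1S=0$ and $\delta_2S=-\phi_1^2/(8g)$.

Let $F=\cos(Q\phi_0+\sum_{j\ge1}\rho_j\phi_j)$ with finitely many real $\rho_j$. Let $K(s)$ be its average at the couplings $(ze^{-s},me^{-s})$. By a change of variables, applying the flow to $S$ and $F$ for a time $\varepsilon$ is equivalent to multiplying $z$ and $m$ by local factors $e^{O(\varepsilon)}$. The transformed average therefore lies between the values $K(s\pm O(\varepsilon))$. For almost every $s$ this gives

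$$
|\langle\delta_kF\rangle-\langle F;\delta_kS\rangle|\le c_k|K'(s)|.\tag{11}
$$

Each $K$ is monotone with values in $[0,1]$. For a countable dense set of vectors $\rho$, labeled by $i$, some $s\in[0,s_0]$ therefore has $\sum_i2^{-i}|K_i'(s)|\le1/s_0$. Let $s_0\to\infty$ so slowly with $\ell$ that (9) remains valid, and take a subsequential limit. The Gaussian bounds give convergence of exponential moments. The left side of (11) vanishes in the limit for all $\rho$, and we may differentiate in $\rho$.

Define $\mathcal B(Fe^{-S})$ as the limit of $\langle F\rangle$, where $F$ is now $e^{iQ\phi_0}$ times a polynomial in $\phi_1,\phi_2,\dots$. We have shown that $\mathcal B\delta_k=-\langle\delta_kS\rangle\mathcal B$. Moreover $\mathcal B\ne0$, because $Q$ disjoint half-discs and (9) give a functional of charge $Q$ whose cosine has average at least $A^Q$.

The functions $Fe^{-S}$ form a Fock module for the oscillators

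$$
J_n=-i\sqrt{2g}\,\Big(\partial_{|n|}+\frac{n\phi_{|n|}}{4g}\Big),\qquad[J_n,J_{-n}]=n .
$$

Its highest weight is $J_0^2/2=gQ^2=(2Q-1)^2/4$. In terms of the Virasoro generators $L_k=\frac12\sum_nJ_{k-n}J_n$, substitution gives $\delta_1=\frac12(L_1-L_{-1})$ and $\delta_2=\frac12(L_2-L_{-2})+\frac14$. Therefore

$$
\mathcal B(L_1-L_{-1})=0,\qquad \mathcal B(L_2-L_{-2})=(\tfrac12-16h)\mathcal B,\qquad h=\frac1{16}\Big(1-\frac{\langle\phi_1^2\rangle}{4g}\Big),\tag{12}
$$

where $0\le h\le1/16$.

These two operators generate all $L_k-L_{-k}$, so (12) fixes $\mathcal B$ on a highest weight module up to a factor. Equations (12) are the gluing conditions of the rectangular boundary state [15]. Under $t=(\zeta+1/\zeta)/2$ they become the Ward identities of a three-point block with primaries of weight $h$ at $t=\pm1$. The term $\frac12$ comes from the Schwarzian derivative.

We now use two standard facts at central charge one. Our Fock module is a direct sum of irreducible modules of weights $n^2/4$ with $n$ odd [16]. The three-point block of such a module with primaries of weights $h_1,h_2$ vanishes unless one of $\sqrt{h_1}\pm\sqrt{h_2}$ belongs to $\{-n/2,-n/2+1,\dots,n/2\}$ [17].

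Since $\mathcal B$ is nonzero on some summand, $2\sqrt h$ is half an odd integer. This forces $h=1/16$, the familiar weight of a change from Neumann to Dirichlet conditions [18]. Hence $\langle\phi_1^2\rangle=0$ in every such limit, and monotonicity in $s$ proves (10).

Consider now a half-disc or half-annulus of fixed shape and growing size, and map it conformally onto the half-plane. On a compact subinterval of $I$ this changes $z$ and $m$ by bounded factors, so (10) applies to every such subinterval. A function whose coefficient $\phi_1$ vanishes on all subintervals is constant. These coefficients thus span a dense set of the neutral functionals on each component of $I$, in the norm given by the Gaussian variance. Every limiting field is consequently constant on each component.

Let $\mu$ be the law of one such constant modulo $2\pi$. Apply (7) to $n$ small half-discs on that component, with $w=1$ and the functionals from (9). Their Fourier coefficients and those of $b$ are nonnegative, so for some $c_1>0$

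$$
\int b(y'-y)^n\,d\mu(y')\le[1-c_1A(1-\cos y)]^n .
$$

Take $n$th roots and let $n\to\infty$. Every $y$ in the support of $\mu$ then has $\cos y=1$. Thus the limiting field is a multiple of $2\pi$ on each component.

We also need a rate of convergence. In a half-disc of radius $3\ell$, let $\bar\phi_\pm$ be the averages over $[0,\ell]$ and $[-\ell,0]$. Put

$$
e=\|\bar\phi_+\|^2+\|\bar\phi_-\|^2+(\bar\phi_+-\bar\phi_-)^2,\qquad p(\ell)=\langle e\rangle .
$$

We know that $p(\ell)\to0$. Let $\tilde e$ be the same quantity at the scale $N\ell$. Inside that larger cell, let $\bar\phi_i$ be the average over $[i\ell,(i+1)\ell]$, and let $e_i$ be the translate of $e$ to $i\ell$, for $|i|<2N$. Suppose that $e_i$ takes its maximum $e_*$ at $i_*$. There are three cases.

In the first case, $e_j>N^{-2}$ for some $|j-i_*|\ge6$. Then $\tilde e\lesssim N^2e_*\le N^4e_*e_j$. The two small cells are disjoint, so (7) bounds the total contribution by $O(N^6)p^2$.

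Otherwise, away from $i_*$ and on each side of it, the $\bar\phi_i$ stay within $1/N$ of a single multiple of $2\pi$. In the second case these two multiples differ and $|i_*|\le N+6$. Then $\tilde e\lesssim e_*$. Form $L$ from the $\bar\phi_i$ in the half-annulus around $i_*\ell$ with radii $3\ell$ and $N\ell/2$. This discretization changes $L$ by a functional of bounded Gaussian variance. Since $|L|\ge2\pi\ln N-O(1)$,

$$
\tilde e\lesssim N^{-2/g}\,e_*\sum_\pm e^{\pm L/(\pi g)} .
$$

By (7) and (8), the sum over $i_*$ contributes at most $N^{1-1/g+o(1)}p$.

In the third case only one multiple of $2\pi$ occurs in $[-N\ell,N\ell]$, apart from the blocks near $i_*$. Split each of the two large averages into six sums $\Sigma$, according to $i$ modulo 6. The blocks away from $i_*$ move each sum by at most one, so $\tilde e\lesssim N^{-2}(e_*+\sum\|\Sigma\|^2)$. The terms of each sum lie in disjoint cells, and weakening gives $\langle\cos\Sigma\rangle\ge(1-p/2)^N$. Hence $\langle\|\Sigma\|^2\rangle\lesssim Np$. Also $\langle e_*\rangle\le4Np$, so this case contributes $O(p/N)$.

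Altogether,

$$
p(N\ell)\le\big[O(N^{-1})+N^{1-1/g+o(1)}\big]p(\ell)+O(N^6)\,p(\ell)^2 .
$$

For a fixed large $N$ and all large $\ell$, the right side is below $p(\ell)/2$. Thus $p$ decays as a power.

Now let $\sigma$ be piecewise smooth, of charge 0 or 1, and supported in the interior of one component of $I$. Let it and the cell have fixed shapes and size $\ell$. Approximate $\sigma$ by $n$ steps, with $n$ a small power of $\ell$. The Gaussian variance of the error is a negative power of $n$. We obtain, for some $c>0$,

$$
\langle\|\phi(\sigma)\|^2\rangle\lesssim\ell^{-c}.\tag{13}
$$

We can now treat the twisted problem. Call $\theta$ *admissible at scale* $r\ge1$ if

$$
\theta=\pi\mathbf 1_{t>0}+\vartheta,\qquad|\vartheta|+|t\dot\vartheta|\lesssim r/|t|\qquad(r\le|t|\le\tau/2),
$$

and the mirror condition holds around $t=\tau$. The twist $\theta_x$ is admissible with $r=\max(1,|x|)$.

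Take a half-annulus with radii $s$ and $Rs$, and first set $\vartheta=0$. Shifting $\phi$ by a linear function of the polar angle removes the twist and gives $f=R^{-1/(4g)}\langle e^{L/(2\pi g)}\rangle$. As $s\to\infty$, pinning makes $L/\ln R$ approach a multiple $2\pi n$. By (8), the value $n$ has probability at most $R^{-n^2/g}$. Thus, for large $R$,

$$
\limsup_{s\to\infty}f\le\sum_nR^{-(n-1/2)^2/g}\le3R^{-1/(4g)} .\tag{14}
$$

The quadratic action of $\vartheta$ tends to zero as $s/r\to\infty$, so it does not affect this limit. Multiply (14) over consecutive half-annuli, with $R$ large. For a half-disc of radius $s\le\tau/2$ and any $\varepsilon>0$, this gives

$$
f\lesssim(s/r)^{-1/(4g)+\varepsilon}.\tag{15}
$$

To remove $\varepsilon$, put $r_j=2^jr$, with $r_J\le\tau/2<r_{J+1}$. Let $V_j^\pm$ be the normalized average of $\phi+\theta$ over $r_j<\pm t<r_{j+1}$, with weight $dt/|t|$. Call a scale $1\le j\le J-3$ *bad* if $\|V_j^\pm\|$ or $|V_j^\pm-V_{j+1}^\pm|$ exceeds $r_j^{-c/8}$ for either sign. Let $k$ be the largest bad scale, with $k=0$ if there is none. We apply (7) with three cells.

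The outer cell has radii $r_{k+3}$ and $r_{J-1}$, with ratio $R$, and is omitted if empty. In it $V_j^+-V_j^-=2\pi n+O(r_j^{-c/8})$ with a single integer $n$. The errors are summable, so $L=(2n-1)\pi\ln R+O(1)$. Therefore

$$
1\lesssim R^{-1/(2g)}\sum_\pm e^{\pm L/(2\pi g)} .
$$

By (8), this cell contributes $O(R^{-1/(4g)})$.

The middle cell has radii $r_{k-1}$ and $r_{k+3}$, with boundary terms kept only on the bad side. There the twist has bounded quadratic action. The indicator of the bad event is at most $r_k^{c/4}$ times the relevant $\|\cdot\|^2$. By (13), this cell contributes $O(r_k^{c/4}r_k^{-c/2})$.

The inner cell is the half-disc of radius $r_{k-1}$, for which we use (15) with $\varepsilon=c/8$. The product of the three contributions is $\lesssim r_k^{-c/8}(\tau/r)^{-1/(4g)}$, which is summable in $k$. For $k=0$ only the outer cell is needed. The half-discs around $0$ and $\tau$ are disjoint, so

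$$
f(\theta)\lesssim(\tau/r)^{-1/(2g)},\qquad
f(\theta)\,\mathrm{Prob}_\theta(\text{some scale is bad})\lesssim r^{-c/8}(\tau/r)^{-1/(2g)} .\tag{16}
$$

Together with (4), this proves $G(\tau,x)\lesssim\tau^{-1/g}$ for bounded $x$, including $x=0$.

For the lower bound we must exclude a cancellation in the average in (4). We first take $x$ large and $\tau\gg x$. The smooth twist

$$
\bar\theta=\arctan(t/x)-\arctan((t-\tau)/x)
$$

is admissible at scale $x$, and $\int|\theta_x-\bar\theta|dt=O(1)$. The weights with twists $\theta_x$ and $\bar\theta$ therefore agree up to bounded factors.

With the twist $\bar\theta$, the field $\phi'=\phi+\bar\theta$ has the untwisted weight multiplied by $e^{M-E/2}$, where

$$
M=\int\phi'\,C^{-1}\bar\theta,\qquad E=\int\bar\theta\,C^{-1}\bar\theta=g^{-1}\ln(\tau/x)+O(1).
$$

We used $C^{-1}=(|\omega|/2\pi g)[1+O(|\omega|^{1/2})]$ at small $\omega$. Jensen's inequality gives $f\gtrsim(\tau/x)^{-1/(2g)}$. By (16), the probability of a bad scale then tends to zero as $x\to\infty$.

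The same holds for the event that no scale is bad but $|V_1^+-V_1^-|>1$. To see this, use the outer cell together with the half-disc of radius $8x$, in which $\bar\theta$ has bounded quadratic action, and apply (13). With probability tending to one, we thus have $n=0$ at both ends, and the two functionals $L$ formed from $\phi'$ are bounded.

The operator $|\omega|$ maps $\arctan(t/x)$ to $t/(t^2+x^2)$. Hence $M$ is $1/(2\pi g)$ times the difference of those two functionals, plus a remainder of uniformly bounded Gaussian variance. For any event $\mathcal E$, the Schwarz inequality gives

$$
\mathrm{Prob}_{\theta_x}(\phi+\bar\theta\in\mathcal E)\lesssim o(1)+\mathrm{Prob}_0(\phi\in\mathcal E)^{1/2}\qquad(x\to\infty).\tag{17}
$$

Decompose $Y_t=(P_x*\phi)(t)+Y_t^\perp$, where $P_x(\omega)=C_x/C$. The Gaussian process $Y^\perp$ is independent of $\phi$. Its spectral density $C-C_x^2/C$ is integrable, so its values at $0$ and $\tau$ decorrelate as $\tau\to\infty$.

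In the untwisted model the spectral measure of $\phi$ is finite, by (13) at low frequency and by the Gaussian bound at high frequency. Also $|P_x|\le1$, and $P_x(\omega)\to0$ for $\omega\ne0$ as $x\to\infty$. Compare $P_x*\phi$ with the average of $\phi$ over a very long interval. Dominated convergence shows that its values at $0$ and $\tau$ approach the same multiple of $2\pi$, uniformly in $\tau$.

By (17), the same is true of $P_x*(\phi+\bar\theta)$ in the twisted model. The shift $P_x*\bar\theta$ tends to $\pi/2$ at both times as $\tau\to\infty$. The average in (4) therefore becomes

$$
e^{-\mathrm{Var}\,Y^\perp/4}\big[1+\sin(2k_Fx+\gamma)+o(1)\big],
$$

where $\tau\to\infty$ first and then $x\to\infty$. Choosing a large $x_0$ at which the sine equals one, we obtain

$$
\liminf_{\tau\to\infty}\tau^{1/g}G(\tau,x_0)>0 .\tag{18}
$$

Analyticity carries this bound back to the defect. By a Gaussian shift, replacing $\Phi(t,x)$ with $\phi(t)$ in each exponential of (4) adds to the twist the terms $\pm(ig/2)\ln[1+x^2/(1+|t|)^2]$ and their translates by $\tau$. These terms and $\alpha$ are analytic for $|\mathrm{Im}\,x|<1$.

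On a compact subset of this strip, the real part of the total twist is admissible. Its imaginary part has bounded quadratic action once its jumps at $0$ and $\tau$ are smoothed. The smoothing costs a bounded factor, and so does the imaginary shift of $\phi$ that removes this part. By (16), the analytic functions $\tau^{1/g}G(\tau,x)$ are therefore locally bounded in the strip, uniformly in $\tau$.

They are also nonnegative on the real axis. If their integral over a real interval tended to zero along a sequence, Montel's theorem would give a limit that vanishes identically. This contradicts (18).

Let $\mathcal N(\epsilon,x)=\int_0^\epsilon\varrho(\epsilon',x)d\epsilon'$. Positivity of $\varrho$ gives $\mathcal N(\epsilon)\le e\,G(1/\epsilon)$ and $G(\tau)\le\mathcal N(\lambda/\tau)+e^{-\lambda/2}G(\tau/2)$. Taking $\lambda$ large transfers both bounds from $G$ to $\mathcal N$. We arrive at our result. **For every $0<g<1$, every $z>0$ and every bounded interval $\Delta$ of positive length, there are constants $c_\pm>0$ such that for all small $\epsilon$**

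$$
\sup_{x\in\Delta}\mathcal N(\epsilon,x)\le c_+\,\epsilon^{1/g},\qquad
\frac1{|\Delta|}\int_\Delta\mathcal N(\epsilon,x)\,dx\ge c_-\,\epsilon^{1/g}.\tag{19}
$$

In this sense $\varrho\sim\epsilon^{1/g-1}$. The interval may contain the defect and may be shorter than the cutoff length. The upper bound at $x=0$ rules out the law $\mathcal N\sim\epsilon^{1/(2g)}$ of Ref. [1]. We have not excluded a still faster decay at an individual point, including $x=0$ itself, and we have not computed $c_\pm$.

With spin, the defect couples to $\cos\phi_\uparrow+\cos\phi_\downarrow$. The free modes $\phi_{\rho,\sigma}=(\phi_\uparrow\pm\phi_\downarrow)/\sqrt2$ have parameters $g_\rho$ and $g_\sigma$. Unequal velocities only require the smaller of their two values of $m$ in (6). Removing one cosine is a weakening, and it leaves the spinless model with parameter $(g_\rho+g_\sigma)/2$. Hence (13) holds for each spin direction whenever $g_\rho+g_\sigma<2$.

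A tunneling electron reverses only the cosine of its own spin. The pinned jumps are therefore $\pi(n_\uparrow,n_\downarrow)$ with $n_\uparrow$ odd and $n_\downarrow$ even, so each free mode jumps by an odd multiple of $\pi/\sqrt2$. Apply (8) to each mode, with $\lambda=\pm1/(2\sqrt2\pi g_{\rho,\sigma})$ in the outer cell. The exponent $1/(4g)$ in (14) and (15) becomes $1/(8g_\rho)+1/(8g_\sigma)$. In the lower bound each mode is shifted by $\bar\theta/\sqrt2$, with $x$ divided by its velocity. Thus (19) holds with

$$
\frac1g\ \to\ \frac12\Big(\frac1{g_\rho}+\frac1{g_\sigma}\Big).\tag{20}
$$

For $g_\sigma=1$ and any $g_\rho<1$ the DOS vanishes with the exponent $(1/g_\rho-1)/2$. This includes the range $1/3<g_\rho<1$, where Ref. [1] found a divergence.

Forward scattering is removed by a unitary transformation [1]. That adds a multiple of $\arctan x$ to $\gamma$ in (4) and affects none of the bounds. An unscreened Coulomb interaction makes $g$ depend on the scale and is not covered by our proof.

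For two Laughlin edges at filling $\nu=1/n$, quasiparticle backscattering is described by (1) with $g=\nu g_\nu$, where $g_\nu$ accounts for the interedge interaction [1]. The electron Green function of one edge is given by the first term of (4), with $(Y_\tau-Y_0)/2$ multiplied by $n$. The proof is unchanged and gives the DOS exponent $1/(\nu g_\nu)-1$ whenever $\nu g_\nu<1$. Without interedge interaction this is $n-1$, the clean-edge value, in place of the $n/2-1$ of Ref. [1].

The proof also identifies the mechanism. The pinning invoked by OF does occur, and it suppresses the fluctuations of $\Phi$ in the electron operator. However, the electron reverses the pinning potential, so the field must move by an odd multiple of $\pi$ and later return. The cheapest such history costs the action $(1/2g)\ln\tau$. This is the orthogonality factor proposed in Refs. [3,5]. Equations (16) and (18) show that all other histories together change it only by a bounded factor.

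In summary, we have proved that a backward scatterer of any strength suppresses the tunneling DOS of a repulsive TL liquid. The exponent is that of an open end, for spinless electrons, for electrons with spin, and for quantum Hall edges. Backward scattering by the tunneling tip itself therefore deepens the zero-bias anomaly of a quantum wire at sufficiently low bias.
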